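\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\cH}{\mathcal H}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\begin{center}
{\Large\bf Global solutions near plane Couette flow for the incompressible Oldroyd-B model at arbitrary Weissenberg number}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that plane Couette flow of an Oldroyd-B fluid between no-slip walls is linearly stable at zero Reynolds number, for every Weissenberg number and every positive solvent fraction, in dimensions two and three. We deduce that, at zero or small Reynolds number, small $H^2$ perturbations generate global solutions which return exponentially to Couette flow. Linear stability at all Weissenberg numbers had been proved by Renardy for the fluid without solvent, and rested on numerical evidence otherwise. The proof works with the divergence of the stress and excludes neutral modes by a reflection and comparison argument.
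\end{abstract}

\section{Introduction and the main result}

We study the incompressible Oldroyd-B system in the channel $\Omega=\{0<x_2<1\}$ of dimension $n=2,3$:
\begin{equation}\label{full}
\left\{\begin{aligned}
&\Sigma+W\big(\partial_t\Sigma+v\cdot\nabla\Sigma-\nabla v\,\Sigma-\Sigma\nabla v^T\big)=(1-\beta)(\nabla v+\nabla v^T),\\
&\rho(\partial_tv+v\cdot\nabla v)-\beta\Delta v+\nabla\Pi=\dv\Sigma,\\
&\dv v=0,\qquad v|_{\partial\Omega}=x_2e_1 .
\end{aligned}\right.
\end{equation}
Here $v$ is the velocity, $(\nabla v)_{ij}=\partial_jv_i$, $\Pi$ is the pressure, and the symmetric matrix $\Sigma$ is the polymer stress. The parameters are the Reynolds number $\rho\ge0$, the Weissenberg number $W>0$ and the solvent fraction $\beta$. The horizontal variable $x_h$, equal to $x_1$ or $(x_1,x_3)$, ranges over $\R^{n-1}$ or over a torus.

Plane Couette flow is the steady solution
\[
v=x_2e_1,\qquad \Sigma=\frac{1-\beta}{W}(\sigma-I),\qquad
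\sigma=I+W(A+A^T)+2W^2e_1\otimes e_1,\qquad A=e_1\otimes e_2 .
\]
A perturbation $(u,\tau)$ of this solution satisfies
\begin{equation}\label{pert}
\left\{\begin{aligned}
&(\partial_t+x_2\partial_1+W^{-1})\tau-A\tau-\tau A^T-\tfrac{1-\beta}{W}(\nabla u\,\sigma+\sigma\nabla u^T)
=-u\cdot\nabla\tau+\nabla u\,\tau+\tau\nabla u^T,\\
&\rho(\partial_tu+x_2\partial_1u+Au+u\cdot\nabla u)-\beta\Delta u+\nabla\Pi=\dv\tau,\\
&\dv u=0,\qquad u|_{\partial\Omega}=0,\qquad (u,\tau)|_{t=0}=(u_0,\tau_0).
\end{aligned}\right.
\end{equation}
When $\rho=0$, the velocity $u=\cU\tau$ is determined by the Stokes system, and $u_0=\cU\tau_0$. The linearized equation is then $\partial_t\tau=\cL\tau$, where
\[
\cL\tau=-x_2\partial_1\tau-W^{-1}\tau+A\tau+\tau A^T+\tfrac{1-\beta}{W}(\nabla u\,\sigma+\sigma\nabla u^T),\qquad u=\cU\tau .
\]

Near the state of rest the model is well understood. Guillop\'e and Saut \cite{GS1} constructed local solutions and small global ones. Zhu \cite{Zhu} and Zhai \cite{Zhai} showed that small solutions are global even without relaxation of the stress; see \cite{CFLW} for recent work on decay.

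Near a shear flow with large $W$, the background stress supplies energy to the perturbation, and instability can occur without inertia. It does occur in Taylor--Couette flow \cite{LSM}. It has also been found numerically in plane Poiseuille flow, for $W$ very large and $\beta$ close to $1$ \cite{KSS}. Plane Couette flow has long been believed to be linearly stable for all $W$ and $\beta$, and the subcritical theory of elastic turbulence \cite{MvS} starts from this belief. It is the elastic counterpart of Romanov's theorem \cite{Rom} for Newtonian fluids. We refer to \cite{RT} for a survey of the model.

For $\beta=0$, the upper convected Maxwell fluid, Gorodtsov and Leonov \cite{GL} found that each wave number carries just two eigenvalues, given by an explicit formula. This led to the following result.

\begin{theorem}[Renardy \cite{R92}]\label{old}
Let $n=2$, $\rho=0$ and $\beta=0$. For every $W>0$ and every wave number, all eigenvalues of the problem linearized at plane Couette flow have negative real part.
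\end{theorem}

For $0<\beta<1$ the dispersion relation involves confluent hypergeometric functions, and the number of eigenvalues grows without bound as $\beta\to0$; see Wilson, Renardy and Renardy \cite{WRR}. All eigenvalues computed in \cite{WRR} are stable. To our knowledge, stability has been proved only for one-dimensional perturbations \cite{GS2} and at low Weissenberg number \cite{R95}. Our main theorem removes both restrictions.

\begin{theorem}\label{main}
Let $n=2,3$, $W>0$ and $0<\beta\le1$. There exist positive constants $C,\delta,\rho_0,c_0$ with the following properties.
\begin{enumerate}
\item[(i)] For $s=0,1,2$ and $t\ge0$,
\[
\|e^{t\cL}\tau_0\|_{H^s}\le Ce^{-\delta t}\|\tau_0\|_{H^s}.
\]
\item[(ii)] Let $0\le\rho\le\rho_0$, let $\tau_0\in H^2$ be symmetric, and let $u_0\in H^2\cap H^1_0$ be divergence free. If $\|(u_0,\tau_0)\|_{H^2}\le c_0$, then \eqref{pert} has a unique global solution with
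\[
(u,\tau)\in C([0,\infty);H^2),\qquad u\in L^2_{\rm loc}([0,\infty);H^3),
\]
and
\[
\|(u,\tau)(t)\|_{H^2}\le Ce^{-\delta t}\|(u_0,\tau_0)\|_{H^2}.
\]
\end{enumerate}
\end{theorem}

\begin{remark}
Neither $W$ nor the coupling $1-\beta$ is assumed small. The decay rate is uniform over all streamwise and spanwise wave numbers.
\end{remark}

\begin{remark}
The constants depend on $W$ and $\beta$, and the proof does not quantify them. Part (ii) shows that a transition of the kind proposed in \cite{MvS} requires a perturbation of finite $H^2$ size. We do not treat large Reynolds numbers.
\end{remark}

\noindent{\bf Scheme of the proof and organization of the paper.}
We start from the idea of \cite{Zhai}, which builds on \cite{Zhu}. The velocity sees the stress only through its projected divergence, so one should study the closed system for that quantity and recover the rest of the stress afterwards. This survives the shear, because the divergence intertwines the upper convected derivatives of tensors and of vectors, a fact used for steady flows in \cite{R85}. At the linear level,
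\begin{equation}\label{key}
(\partial_t+x_2\partial_1+W^{-1}-A)\dv\tau=\tfrac{1-\beta}{W}\Delta_\sigma u,
\qquad \Delta_\sigma=\sigma:\nabla^2=\Delta+2W\partial_1\partial_2+2W^2\partial_1^2 .
\end{equation}
For a normal mode, \eqref{key} makes $\dv\tau$ solenoidal and the pressure harmonic. The wall-normal velocity then solves a second order equation with a harmonic source and four boundary conditions. This is a form of the factorization known from \cite{GL,WRR}.

The new step is to show that this overdetermined problem has no neutral solution. To a solution of the adjoint equation we attach a curve of harmonic functions, and a neutral mode forces such a curve to cross itself. We exclude a crossing by comparing the solution with its reflection in the critical layer. This is done in Section 2.

Section 3 has three subsections. The first proves decay in $L^2$. The second controls derivatives through an effective shear stress, which takes the place of the effective velocity of \cite{Has,Zhai}. The third treats the nonlinear problem.

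\medskip
\noindent{\bf Notations.} We write $a\lesssim b$ for $a\le Cb$, with $C$ independent of the solution, of the frequency and of $\rho$. The $L^2$ norm and pairing are $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$. The subscript $h$ on a vector or a derivative selects the horizontal components.

\section{Preliminaries}

We first recall two standard facts.

\begin{lemma}\label{stokes}
Let $j=0,1,2$. Suppose that $-\beta\Delta u+\nabla\Pi=f$ and $\dv u=\dv r$ in $\Omega$, with $u\in H^1_0$ and $r_2|_{\partial\Omega}=0$. Then
\[
\|u\|_{H^{j+1}}+\|\nabla\Pi\|_{H^{j-1}}\lesssim\|f\|_{H^{j-1}}+\|\dv r\|_{H^j}+\|r\| .
\]
\end{lemma}

For $r=0$ this is the energy estimate combined with local regularity for the Stokes system \cite{Gal}. In general one subtracts the horizontal field $6x_2(1-x_2)\nabla_h\Delta_h^{-1}\dv_h\int_0^1r_h\,dx_2$. The remaining divergence has zero vertical mean, and is removed on bounded cells after a horizontal partition of unity.

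\begin{lemma}[Gearhart--Pr\"uss \cite{Pr}]\label{GP}
A strongly continuous semigroup on a Hilbert space decays exponentially in norm if the resolvent of its generator exists and is uniformly bounded on $\{\re\lambda>0\}$.
\end{lemma}

The rest of this section concerns an ordinary differential operator on $\R$. Fix $\varepsilon>0$ and $\omega\ge0$, and put
\[
w=\varepsilon+\omega,\qquad \kappa^2=1+\omega^2,\qquad S=1+iwy,\qquad T=1+i\varepsilon y,\qquad m=\omega/T,
\]
\[
L\phi=T(\phi''-\phi)+2i\omega\phi'-2\omega w\phi,\qquad \cH=\{h:\ h''=h\}.
\]
Our goal is Corollary \ref{neutral}. We work with the solutions $X=(U,V)$ of the adjoint system
\begin{equation}\label{adj}
U'=V+2imU,\qquad V'=(1+2wm)U .
\end{equation}
For every $\phi$ they satisfy
\begin{equation}\label{green}
(U\phi'-V\phi)'=T^{-1}U\,L\phi .
\end{equation}

\begin{lemma}\label{flux}
Let $P=\re(V\overline U)$.
\begin{enumerate}
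\item[(a)] If $X\ne0$ solves \eqref{adj} and $P(0)\ge0$, then $U(y)\neq0$ for all $y>0$.
\item[(b)] There is a solution with $P<0$ on $\R$ which decays exponentially at $+\infty$.
\item[(c)] If $I$ is an open interval, $\phi\in H^1_0(I)$ and $L\phi=0$, then $\phi=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $|m|^2=\omega\re m\le\omega^2$, there is $c_1>0$ such that
\begin{equation}\label{Pprime}
P'=|V+imU|^2+\big(1+(2w-\omega)\re m\big)|U|^2\ge c_1|X|^2\ge2c_1|P| .
\end{equation}
This proves (a).

For (b), take solutions with $U(j)=0$ and $|X(0)|=1$, and let $j\to+\infty$ along a subsequence. The limit has $P\le0$, hence $P<0$. By \eqref{Pprime}, both $P(y)$ and $\int_y^\infty|X|^2$ decay exponentially. So does $X$, because \eqref{adj} has bounded coefficients.

For (c), observe that $X=\exp(2i\int_0^ym)\,(\phi,\phi')$ solves \eqref{adj}, with $P=|T|^{4\omega/\varepsilon}\re(\phi'\overline\phi)$. If $P>0$ at some point, then $P$ grows exponentially to the right of it. This contradicts the boundary condition if the right endpoint of $I$ is finite, and $\phi\in H^1$ if it is infinite. The left endpoint excludes $P<0$ in the same way. Thus $P\equiv0$, and $X=0$ by \eqref{Pprime}.
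\end{proof}

For a solution $X$ of \eqref{adj} we define
\[
F=yU,\qquad Y=yV-U,\qquad Z=Y+i\omega F,\qquad K=|Z|^2-\kappa^2|F|^2,\qquad R+i\Theta=Y\overline F,
\]
with $R,\Theta$ real. We also set $\mu=S/(yT)=\mu_1+i\mu_2$ and $q=\omega-\mu_2$, so that
\begin{equation}\label{mu}
\mu_2=\frac{\omega}{|T|^2},\qquad \mu_1=\frac{1+\varepsilon wy^2}{y|T|^2}=\frac1y+\varepsilon y\mu_2,\qquad q=\varepsilon^2y^2\mu_2 .
\end{equation}
The function $\mu F=SU/T$ is smooth, and \eqref{adj} becomes
\begin{equation}\label{FY}
F'=Y+2\mu F,\qquad Y'=F-2i\omega\mu F .
\end{equation}
In particular $Z'=\kappa^2F+i\omega Z$. Using $K=|Y|^2-|F|^2+2\omega\Theta$, we obtain
\begin{align}
(|Z|^2)'&=2\kappa^2R,\qquad K'=-4\kappa^2\mu_1|F|^2,\qquad K(0)=|Z(0)|^2=|U(0)|^2,\label{ZK}\\
R'&=|Y+i\mu_2F|^2+(1+2\omega\mu_2-\mu_2^2)|F|^2+2\mu_1R\label{R1}\\
&=K+2(1+\omega\mu_2)|F|^2+2\mu_1R-2q\Theta,\label{R2}\\
\Theta'&=2\mu_1\Theta-2\mu_2R-2\omega\mu_1|F|^2 .\label{Theta}
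\end{align}

If $\mu$ is replaced by $0$, the solutions of \eqref{FY} are the pairs $(h,h')$ with $h\in\cH$. For such $h$ put
\[
Z_h=h'+i\omega h,\qquad K_h=|Z_h|^2-\kappa^2|h|^2,\qquad R_h+i\Theta_h=h'\overline h,\qquad J(h)=R_h(0).
\]
Then $K_h$ and $\Theta_h$ are constant, and
\begin{equation}\label{harm}
(|Z_h|^2)'=2\kappa^2R_h,\qquad
R_h(s)=\tfrac12\big(|h(0)|^2+|h'(0)|^2\big)\sinh2s+J(h)\cosh2s .
\end{equation}
We attach to $X$ the curve $y\mapsto h_y=h_y[X]\in\cH$ given by
\[
h_y(s)=F(y)\cosh(s-y)+Y(y)\sinh(s-y).
\]
It depends linearly on $X$. At the point $y$, the quantities $Z,K,R,\Theta$ of $X$ agree with those of $h_y$. If $X\neq0$ and $y\ne0$, then $h_y\neq0$. By \eqref{FY},
\begin{equation}\label{curve}
\partial_yh_y(s)=2(\mu F)(y)\big(\cosh(s-y)-i\omega\sinh(s-y)\big).
\end{equation}

\begin{lemma}\label{compare}
Let $c>0$ and $h=h_c$, and assume $J(h)\ge0$. Then
\[
|Z(y)|\ge|Z_h(y)|\quad\text{for }0\le y\le c,\qquad\text{and}\qquad 4\int_0^c\mu_1|F|^2\,dy\ge|h(0)|^2 .
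\]
\end{lemma}

\begin{proof}
We claim that $R\le R_h$ on $(0,c]$. By \eqref{harm}, the function $y^{-1}e^{-2y}R_h(y)$ is nonnegative and nonincreasing for $y>0$. So the claim holds wherever $R\le0$.

By \eqref{R1} and $0\le\mu_2\le\omega$, we have $R'\ge2|R|+2\mu_1R$. Hence, if $R(y)>0$, then $R$ stays positive on $[y,c]$ and $s^{-1}e^{-2s}R(s)$ increases there. Since $R(c)=R_h(c)$, the claim follows.

By \eqref{ZK} and \eqref{harm}, $|Z|^2-|Z_h|^2$ is therefore nonincreasing on $[0,c]$. It vanishes at $c$, which gives the first assertion. The second is the case $y=0$ of the first, because
\[
|Z(0)|^2=K(c)+4\kappa^2\int_0^c\mu_1|F|^2\,dy,\qquad |Z_h(0)|^2=K(c)+\kappa^2|h(0)|^2 .\qedhere
\]
\end{proof}

\begin{lemma}\label{sign}
If $X\ne0$ and $P(0)\ge0$, then $J(h_c)<0$ for every $c>0$.
\end{lemma}

\begin{proof}
We use a weighted combination of $R$, $\Theta$ and $K$ on $y>0$.

\emph{Step 1. The weights.} Let $\theta$ solve
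\[
\theta'=2\mu_2(\varepsilon^2y^2-\theta^2)=2q-2\mu_2\theta^2,\qquad\theta(0)=0 .
\]
Then
\begin{equation}\label{theta}
\frac{q}{2\mu_1}\le\theta\le\min(\varepsilon y,\,2yq).
\end{equation}
Indeed, $\varepsilon y$ is a supersolution, and $\theta'\le2q$ with $q$ nondecreasing. This gives the upper bounds. The function
\[
\theta_-=\frac q{2\mu_1}=\frac{\omega\varepsilon^2y^3}{2(1+\varepsilon wy^2)}
\]
satisfies $0\le\theta_-\le\varepsilon y/2$. It is a subsolution, since
$\theta_-'\le3\theta_-/y\le\frac32q\le2\mu_2(\varepsilon^2y^2-\theta_-^2)$.

Define
\[
\alpha(y)=\frac1{y^2}\exp\Big(-2\int_0^y\mu_2(s)\big(\varepsilon s-\theta(s)\big)ds\Big),\qquad
\gamma(y)=\frac1y+\int_0^y\Big(\frac1{s^2}-\alpha(s)\Big)ds .
\]
Then $0<y\alpha\le1/y\le\gamma$, and
\begin{equation}\label{weights}
\alpha'=-2\mu_1\alpha+2\mu_2\alpha\theta,\qquad(\alpha\theta)'=2q\alpha-2\mu_1\alpha\theta,\qquad\gamma'=-\alpha .
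\end{equation}

\emph{Step 2. An identity.} Put $G=\alpha R+\alpha\theta\,\Theta+\gamma K$. By \eqref{ZK}, \eqref{R2}, \eqref{Theta} and \eqref{weights}, the terms in $R$, $\Theta$ and $K$ cancel in $G'$. What remains is
\[
G'=-4\nu\mu_1|F|^2,\qquad
\nu=\kappa^2\gamma+\frac{\omega\alpha\theta}2-\frac{(1+\omega\mu_2)\alpha}{2\mu_1}.
\]
As $y\to0$ we have $\alpha=y^{-2}+O(1)$, $\alpha\theta=O(y)$ and $\gamma=y^{-1}+O(y)$. Moreover
\[
R=y^2P-y|U|^2,\qquad|U|^2=|U(0)|^2+2yP(0)+O(y^2),\qquad K=|U(0)|^2+O(y^2).
\]
Thus $G(0+)=-P(0)$, and
\begin{equation}\label{identity}
-P(0)=G(c)+4\int_0^c\nu\mu_1|F|^2\,dy .
\end{equation}

\emph{Step 3. The function $\nu$ is positive and nonincreasing.} Positivity follows from $\alpha/\mu_1\le y\alpha\le\gamma$ and $1+\omega\mu_2\le\kappa^2$. From \eqref{weights},
\[
-\frac{2\nu'}{\alpha}=\frac{2\mu_1\mu_2\theta-\mu_1'}{\mu_1^2}
+\omega\Big(\frac{2|\mu|^2\theta}{\mu_1}+\Big(\frac{\mu_2}{\mu_1}\Big)'\Big).
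\]
We use $2\mu_1\theta\ge q$ in both terms. Since $\mu_2'\le0$, \eqref{mu} gives
\[
2\mu_1\mu_2\theta-\mu_1'\ge(\varepsilon y\mu_2)^2-\varepsilon\mu_2+y^{-2}>0 .
\]
With $z=\varepsilon wy^2$ we have $\mu_2/\mu_1=\omega y/(1+z)$ and $|\mu|^2q/\mu_1^2=\omega\varepsilon^2y^2|S|^2/(1+z)^2$. Hence
\[
\frac{2|\mu|^2\theta}{\mu_1}+\Big(\frac{\mu_2}{\mu_1}\Big)'\ge\omega\,\frac{z^2+1-z}{(1+z)^2}\ge0 .
\]

\emph{Step 4. Conclusion.} Suppose that $h=h_c$ has $J(h)\ge0$. Write $p=h(0)$ and $r=h'(0)$, so that $(p,r)\neq0$. By \eqref{identity}, Step 3 and Lemma \ref{compare},
\[
-P(0)\ge G(c)+\nu(c)|p|^2 .
\]
At $y=c$ we have
\[
R\ge c(|p|^2+|r|^2),\qquad \Theta=\im(r\overline p),\qquad K=|r+i\omega p|^2-\kappa^2|p|^2 .
\]
Put $b=\theta(c)/(2c)$, so that $0\le b\le q(c)\le\omega$ by \eqref{theta}. We evaluate all coefficients at $c$ and use $\gamma\ge c\alpha$ and $1/\mu_1\le c$. This gives
\begin{align*}
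-\frac{P(0)}{c\alpha}&\ge|p|^2+|r|^2+|r+i\omega p|^2+2b\im(r\overline p)+\Big(\omega b-\frac{1+\omega\mu_2}2\Big)|p|^2\\
&=2\Big|r+\frac i2(\omega+b)p\Big|^2+\frac12(1+\omega q-b^2)|p|^2>0,
\end{align*}
which contradicts $P(0)\ge0$.
\end{proof}

System \eqref{adj} is invariant under the reflection
\[
X^\sharp(y)=\big(\overline{U(-y)},\,-\overline{V(-y)}\big).
\]
We write $P^\sharp,F^\sharp,K^\sharp$ for the quantities built from $X^\sharp$. For $h\in\cH$ let $h^\sharp(s)=-\overline{h(-s)}$. Then
\begin{equation}\label{refl}
P^\sharp(0)=-P(0),\qquad K^\sharp(y)=K(-y),\qquad h_y[X^\sharp]=(h_{-y}[X])^\sharp,\qquad J(h^\sharp)=-J(h).
\end{equation}

\begin{lemma}\label{inject}
If $X\neq0$, the curve $y\mapsto h_y$ is injective on $\R$.
\end{lemma}

\begin{proof}
Suppose that $h_{y_0}=h_{y_1}=h$ with $y_0<y_1$. Then $K(y_0)=K(y_1)$. The zeros of $F$ are isolated, so by \eqref{ZK} the function $K$ is strictly increasing on $(-\infty,0]$ and strictly decreasing on $[0,\infty)$. Hence $y_0=-a<0<c=y_1$. Replacing $X$ by $X^\sharp$, which exchanges $a$ and $c$, we may assume $P(0)\le0$.

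Since $h_a[X^\sharp]=h^\sharp$, Lemma \ref{sign} applied to $X^\sharp$ gives
\begin{equation}\label{Jpos}
J(h)>0 .
\end{equation}
The same lemma applied to $X$ now forces $P(0)<0$. In particular $X$ and $X^\sharp$ are linearly independent. For $\eta\in\mathbb C$, the value of $\re(V\overline U)$ at $0$ for the solution $X^\sharp-\eta X$ is $(1-|\eta|^2)|P(0)|$. Therefore
\begin{equation}\label{family}
\text{Lemmas \ref{flux}(a) and \ref{sign} apply to }X^\sharp-\eta X\text{ whenever }|\eta|\le1 .
\end{equation}

First, $F^\sharp(y)\neq\eta F(y)$ for $y>0$ and $|\eta|\le1$. This means $|F^\sharp|>|F|$ on $(0,\infty)$, so $K^\sharp<K$ there by \eqref{ZK}. Thus $K(c)=K^\sharp(a)<K(a)$, and $a<c$. By \eqref{Jpos} and Lemma \ref{compare},
\begin{equation}\label{lower}
|Z(a)|\ge|Z_h(a)| .
\end{equation}

We now prove the opposite strict inequality. By \eqref{family}, $J(h^\sharp-\eta h_a)<0$ for $|\eta|\le1$. For $g\in\cH$ define
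\[
\ell_\zeta(g)=g'(0)-\zeta g(0)\quad(\zeta\in\mathbb C),\qquad\ell_\infty(g)=g(0).
\]
Let $\zeta\in i\R\cup\{\infty\}$. Then $\ell_\zeta(g)=0$ implies $J(g)=0$. Hence $\ell_\zeta(h^\sharp)\ne\eta\,\ell_\zeta(h_a)$ for all $|\eta|\le1$, and so
\[
|\ell_\zeta(h_a)|<|\ell_\zeta(h^\sharp)|=|\ell_\zeta(h)| .
\]
The only possible pole of $\zeta\mapsto\ell_\zeta(h_a)/\ell_\zeta(h)$ on the Riemann sphere is $h'(0)/h(0)$. By \eqref{Jpos} it lies in the open right half-plane. The maximum principle yields
\[
|\ell_\zeta(h_a)|<|\ell_\zeta(h)|\qquad\text{for }\re\zeta\le0 .
\]
Finally, every $g\in\cH$ satisfies $Z_g(a)=(\cosh a+i\omega\sinh a)\,\ell_{\zeta_*}(g)$, where
\[
\zeta_*=-\frac{\sinh a+i\omega\cosh a}{\cosh a+i\omega\sinh a},\qquad
\re\zeta_*=-\frac{\kappa^2\sinh a\cosh a}{|\cosh a+i\omega\sinh a|^2}<0 .
\]
Thus $|Z(a)|=|Z_{h_a}(a)|<|Z_h(a)|$, in contradiction with \eqref{lower}.
\end{proof}

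\begin{corollary}\label{neutral}
Let $I$ be a nonempty open interval, bounded or not. If $\phi\in H^2_0(I)$ and $g\in\cH$ satisfy $L\phi=Sg$ on $I$, then $\phi=0$ and $g=0$.
\end{corollary}

\begin{proof}
By Lemma \ref{flux}(c) it suffices to exclude $g\ne0$. Since $T/S$ and $1/S$ are bounded, $g\in L^2(I)$. This settles the case $I=\R$.

Let $I=(y_0,y_1)$ be bounded. By \eqref{green}, $\int_I\mu Fg\,dy=0$ for every solution $X$. So the bilinear pairing $(X,\tilde g)\mapsto\int_I\mu F\tilde g\,dy$, between the two-dimensional space of solutions and $\cH$, is degenerate. Hence there is $X\ne0$ with $\int_I\mu F\tilde g\,dy=0$ for all $\tilde g\in\cH$. The last factor in \eqref{curve} belongs to $\cH$ as a function of $y$. It follows that $h_{y_0}=h_{y_1}$, contrary to Lemma \ref{inject}.

If $I$ is a half-line, the symmetry $\phi(y)\mapsto\overline{\phi(-y)}$ reduces us to $I=(y_0,\infty)$ and $g=e^{-y}$. Take $X$ from Lemma \ref{flux}(b). By \eqref{green} and \eqref{FY},
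\[
\int_I\mu Fe^{-y}\,dy=0,\qquad\big((F+Y)e^{-y}\big)'=2(1-i\omega)\mu Fe^{-y}.
\]
Hence $Y(y_0)=-F(y_0)$, and so $K(y_0)=0=K(+\infty)$. The monotonicity of $K$ gives $y_0<0$. Now $h_{y_0}$ is a nonzero multiple of $e^{-s}$, so $J(h_{|y_0|}[X^\sharp])>0$ by \eqref{refl}. Since $P^\sharp(0)>0$, this contradicts Lemma \ref{sign}.
\end{proof}

\section{The proof of Theorem \ref{main}}

By Lemma \ref{stokes}, $\cL$ is a bounded perturbation of $-x_2\partial_1$ on $H^s$ for $s=0,1,2$. It therefore generates a strongly continuous group on each of these spaces.

\subsection{The $L^2$ estimates of the linearized solutions}

We take the Fourier transform in $x_h$, with dual variable $\xi$ and $k=|\xi|$. Then $\nabla_h$ becomes $i\xi$, and $\cL$ becomes a bounded operator $\cL_\xi$ on $L^2(0,1)$. We claim that for each $\beta_0\in(0,1]$,
\begin{equation}\label{resolvent}
\|\tau\|\lesssim\|(\lambda-\cL_\xi)\tau\|\qquad\text{uniformly in }\xi,\quad\lambda\in i\R,\quad\beta\in[\beta_0,1].
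\end{equation}

Put $S=1+W(\lambda+i\xi_1x_2)$ and $M\tau=W^{-1}S\tau-A\tau-\tau A^T$. Since $\re S=1$ and $\tau\mapsto A\tau+\tau A^T$ is nilpotent, $M^{-1}$ is uniformly bounded. With $u=\cU\tau$ and $H=M^{-1}(\lambda-\cL_\xi)\tau$, we have
\[
\tau=H+\tilde\tau,\qquad M\tilde\tau=\tfrac{1-\beta}W(\nabla u\,\sigma+\sigma\nabla u^T).
\]
So \eqref{resolvent} follows once we prove
\begin{equation}\label{goal}
\|\nabla u\|\lesssim\|H\| .
\end{equation}

In $\dv(M\tilde\tau)$, the term containing the derivative of $S$ cancels $\dv(\tilde\tau A^T)$. Hence $f=\dv\tilde\tau$ satisfies $(S-WA)f=(1-\beta)\Delta_\sigma u$, which is the stationary form of \eqref{key}. Since $A^2=0$, we arrive at the closed system
\begin{equation}\label{closed}
\left\{\begin{aligned}
&-\beta\Delta u-f+\nabla\Pi=\dv H,\qquad\dv u=0,\qquad u\in H^1_0,\\
&f=(1-\beta)\big(S^{-1}\Delta_\sigma u+WS^{-2}(\Delta_\sigma u_2)\,e_1\big).
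\end{aligned}\right.
\end{equation}
The formula for $f$ and $S'=iW\xi_1$ show that $\dv f=0$. Also $u_2'=-i\xi\cdot u_h$, so $u_2\in H^2_0$ and $|\nabla u_2|\le k|u|$.

Test \eqref{closed} with $u$ and integrate by parts. The matrix $\sigma$ is positive definite and $\re S^{-1}>0$, so the principal part of the term $S^{-1}\Delta_\sigma u$ has the favorable sign. The other terms give
\begin{equation}\label{garding}
\|\nabla u\|\lesssim\|H\|+|\xi_1|\,\|S^{-2}u\|+\|S^{-2}\nabla u_2\|\lesssim\|H\|+k\|S^{-2}u\| .
\end{equation}
We fix a small $d>0$ and distinguish three cases.

\emph{Case 1: $k\le d$.} Poincar\'e's inequality and \eqref{garding} give \eqref{goal}.

\emph{Case 2: $k>d$ and $|\xi_1|\le dk$.} Test \eqref{closed} with the divergence free field $\varphi\in H^1_0$ defined by $\varphi_2=u_2$ and $\varphi_h=ik^{-2}\xi u_2'$. We have $\|\nabla\varphi\|=k^{-1}\|\Delta u_2\|$. Because $\beta\Delta u+f$ is divergence free, the result is
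\[
k^{-2}\big\langle\beta\Delta u_2+(1-\beta)S^{-1}\Delta_\sigma u_2,\,\Delta u_2\big\rangle=-\langle H,\nabla\varphi\rangle .
\]
Now $\|(\Delta_\sigma-\Delta)u_2\|\lesssim|\xi_1|\|\nabla u_2\|\le d\|\Delta u_2\|$. Taking real parts, we obtain for small $d$
\[
\|\nabla u_2\|\le k^{-1}\|\Delta u_2\|\lesssim\|H\| .
\]
Since $|\xi_1|\|u\|\le d\|\nabla u\|$, the first inequality in \eqref{garding} gives \eqref{goal}.

\emph{Case 3: $k>d$ and $|\xi_1|>dk$.} By complex conjugation we may assume $\xi_1>0$. In the variable $y=k(x_2+\im\lambda/\xi_1)$, system \eqref{closed} and estimate \eqref{garding} keep their form. They now hold on an interval of length at least $d$, with $|\xi|=1$ and
\[
S=1+iwy,\qquad w=W\xi_1\in[dW,W].
\]
If \eqref{goal} fails, there is a sequence of such problems with $\|\nabla u\|=1$ and $\|H\|\to0$. Extend $u$ by zero to $\R$. Along a subsequence, $\xi$ and $\beta$ converge, the endpoints converge in $[-\infty,\infty]$, and $u$ converges weakly in $H^1(\R)$ and locally uniformly.

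By \eqref{garding}, $\|S^{-2}u\|$ is bounded from below. As $S^{-2}\to0$ at infinity uniformly along the sequence, the limit $u$ is not zero. So the limiting open interval $I$ is nonempty. Passing to the limit against divergence free test fields, we find that $u\in H^1_0(I)$ solves \eqref{closed} with $H=0$ and some pressure $\Pi$.

Since $\dv f=0$, we have $\Pi\in\cH$. Set $\varepsilon=\beta w$ and $\omega=(1-\beta)w$. Then
\[
\beta S\Delta+(1-\beta)\Delta_\sigma=L,
\]
and the second component of \eqref{closed} reads $Lu_2=S\Pi'$. Corollary \ref{neutral} gives $u_2=0$ and $\Pi'=0$, hence $\Pi=\Pi''=0$. The horizontal components now read $Lu_h=0$, so $u_h=0$ by Lemma \ref{flux}(c). This contradiction completes the proof of \eqref{resolvent}.

Fix $\xi$. The operator $\cL_\xi$ is norm continuous in $\beta\in[\beta_0,1]$. For $\beta=1$ it is a multiplication operator with spectrum on $\{\re\lambda=-1/W\}$. By \eqref{resolvent} and the method of continuity, $i\R$ lies in the resolvent set for all $\beta\in[\beta_0,1]$. The Riesz projection for the part of the spectrum in $\{\re\lambda>0\}$ is then norm continuous in $\beta$. It vanishes at $\beta=1$, so it vanishes identically.

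Thus $(\lambda-\cL_\xi)^{-1}$ is holomorphic on $\{\re\lambda\ge0\}$ and tends to zero at infinity. By the maximum principle, the bound \eqref{resolvent} extends to this half-plane with the same constant. Plancherel's theorem and Lemma \ref{GP} prove part (i) for $s=0$.

\subsection{The higher order estimates of the linearized solutions}

Let $s\in\{1,2\}$ and assume part (i) for $s-1$. Let $\tau=e^{t\cL}\tau_0$ and $u=\cU\tau$. Horizontal derivatives commute with $\cL$ and $\cU$, so
\[
D(t):=\|\tau(t)\|_{H^{s-1}}+\|\nabla_h\tau(t)\|_{H^{s-1}}\lesssim e^{-\delta t}\|\tau_0\|_{H^s}.
\]
It remains to estimate $\chi=\partial_2^s\tau$.

Denote by $\tau_{h2}$ the horizontal vector with components $\tau_{i2}$, $i\neq2$. The effective shear stress $\Gamma=\beta\partial_2u_h+\tau_{h2}$ satisfies
\[
\partial_2\Gamma=\nabla_h\Pi-\beta\Delta_hu_h-\dv_h\tau_{hh}.
\]
By Lemma \ref{stokes}, together with Ne\v cas' inequality when $s=1$,
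\[
\|\nabla_hu\|_{H^s}\lesssim D,\qquad
\|\nabla_h\Pi\|_{H^{s-1}}\lesssim\|\nabla\Pi\|_{H^{s-2}}+\|\nabla\nabla_h\Pi\|_{H^{s-2}}\lesssim D .
\]
Hence $\|\partial_2^s\Gamma\|\lesssim D$. Using also $\partial_2u_2=-\dv_hu_h$, we get
\[
\big\|\partial_2^s\nabla u+\beta^{-1}\chi_{h2}\otimes e_2\big\|\lesssim D .
\]
Applying $\partial_2^s$ to $\partial_t\tau=\cL\tau$ therefore gives
\[
\|(\partial_t+x_2\partial_1)\chi-N\chi\|\lesssim D,
\]
where $N$ is the constant linear map
\[
N\chi=-\frac\chi W+A\chi+\chi A^T-\frac{1-\beta}{\beta W}\big(\chi_{h2}\otimes\sigma e_2+\sigma e_2\otimes\chi_{h2}\big).
\]
Order the entries of $\chi$ as $\chi_{22}$, $\chi_{h2}$, $\chi_{hh}$. Then $N$ is triangular, with diagonal entries $-1/W$, $-1/(\beta W)$ and $-1/W$ respectively. So $e^{tN}$ decays exponentially. Duhamel's formula along the Couette flow gives $\|\chi(t)\|\lesssim e^{-\delta t}\|\tau_0\|_{H^s}$, after decreasing $\delta$. Part (i) is proved.

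\subsection{Completion of the proof of Theorem \ref{main}}

The local theory is classical \cite{GS1}. There is a unique maximal solution in the class stated in (ii). It satisfies $\rho\,\partial_tu\in C_tL^2\cap L^2_tH^1$ locally in time, and it continues as long as $\|(u,\tau)\|_{H^2}$ stays bounded. The usual iteration, bounded in this class and contracting at the $L^2$ level, needs only linear Stokes and transport estimates. It applies in the channel because $x_2e_1$ is smooth, bounded and tangent to the walls.

Let $C_0\ge1$ and $\delta$ be the constants of part (i) for $s=2$, and fix $t_*$ with $3C_0e^{-\delta t_*}\le\frac14$. From now on, constants may depend on $t_*$. For $t_1\le t_*$ in the interval of existence, set
\[
E(t)=\|\tau(t)\|_{H^2}+\rho\|\partial_tu(t)\|,\qquad E_*=\sup_{[0,t_1]}E,
\]
and assume that $E_*$ and $\rho$ are small. All time norms below are taken on $[0,t_1]$.

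\emph{The inertial term.} Put $f_\rho=\rho(\partial_tu+x_2\partial_1u+Au+u\cdot\nabla u)$. Testing the momentum equation with $u$ gives $\|u\|_{H^1}\lesssim E$. Lemma \ref{stokes} then gives $\|u\|_{H^2}\lesssim E+\rho E\|u\|_{H^2}$. With the stress equation we conclude that
\begin{equation}\label{uH2}
\|u\|_{H^2}+\|\partial_t\tau\|\lesssim E .
\end{equation}
If $\rho>0$, differentiate the momentum equation in time and test with $\partial_tu$. The terms $\rho A\partial_tu$ and $\rho\,\partial_tu\cdot\nabla u$ are absorbed by the viscosity, and we obtain
\[
\rho\frac d{dt}\|\partial_tu\|^2+\beta\|\nabla\partial_tu\|^2\lesssim E^2 .
\]
By Poincar\'e's inequality and \eqref{uH2}, for small $\rho$,
\begin{equation}\label{inertia}
\rho\|\partial_tu(t)\|\le e^{-\delta t}E(0)+C\rho E_*,\qquad
\|f_\rho\|_{L^2_tH^1}\lesssim\rho^{1/2}E_* .
\end{equation}
These bounds are trivial if $\rho=0$. In both cases Lemma \ref{stokes} yields
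\begin{equation}\label{uH3}
\|u\|_{L^2_tH^3}+\|\nabla\Pi\|_{L^2_tH^1}\lesssim E_* .
\end{equation}

\emph{The transport term.} In Duhamel's formula, $u\cdot\nabla\tau$ would lose a derivative. We remove it by the standard passage to Lagrangian variables. Let $\Phi(t)$ be the flow of $x_2e_1+u$, composed on the right with the inverse of the Couette flow. It is a volume preserving diffeomorphism of $\Omega$, and
\[
(\partial_t+x_2\partial_1)(\Phi-x)=A(\Phi-x)+u\circ\Phi,\qquad\Phi(0,x)=x .
\]
By \eqref{uH3}, $\|\Phi-x\|_{L^\infty_tH^3}\lesssim E_*$. Consequently composition with $\Phi^{\pm1}$ has norm at most $2$ on $H^j$ for $0\le j\le3$. The matrix $B=(\nabla\Phi)^{-1}$ satisfies $\|B-I\|_{L^\infty_tH^2}\lesssim E_*$.

Let $(u^\flat,\Pi^\flat,\tau^\flat)=(u,\Pi,\tau)\circ\Phi$, so that $(\nabla u)\circ\Phi=\nabla u^\flat B$. Multiplication by an $H^2$ function is bounded on $H^1$ and on $H^2$. Hence the chain rule, \eqref{inertia} and \eqref{uH3} give
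\[
\|-\beta\Delta u^\flat+\nabla\Pi^\flat-\dv\tau^\flat\|_{L^2_tH^1}\lesssim(E_*+\rho^{1/2})E_* .
\]
By Piola's identity,
\[
\dv u^\flat=\operatorname{tr}\big(\nabla u^\flat(I-B)\big)=\dv\big((I-B)u^\flat\big).
\]
The middle expression is $O(E_*^2)$ in $L^2_tH^2$. The field $(I-B)u^\flat$ vanishes on the walls and is $O(E_*^2)$ in $L^2_tL^2$. Lemma \ref{stokes} thus implies
\[
\|u^\flat-\cU\tau^\flat\|_{L^2_tH^3}+\|(\nabla u)\circ\Phi-\nabla\cU\tau^\flat\|_{L^2_tH^2}\lesssim(E_*+\rho^{1/2})E_* .
\]
We also have $(\partial_t+x_2\partial_1)\tau^\flat=(\partial_t\tau+x_2\partial_1\tau+u\cdot\nabla\tau)\circ\Phi$. The stress equation in \eqref{pert} therefore gives
\[
\|\partial_t\tau^\flat-\cL\tau^\flat\|_{L^1_tH^2}\lesssim(E_*+\rho^{1/2})E_*,\qquad\tau^\flat(0)=\tau_0 .
\]

\emph{The continuity argument.} Duhamel's formula, part (i) and \eqref{inertia} now yield
\[
E(t)\le3C_0e^{-\delta t}E(0)+C_1(E_*+\rho^{1/2})E_*,\qquad0\le t\le t_1 .
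\]
Choose $\rho_0$ and $E(0)$ so small that the preceding estimates apply when $E_*\le4C_0E(0)$, and that
\[
4C_0C_1\big(4C_0E(0)+\rho_0^{1/2}\big)\le\tfrac14 .
\]
Then the bound $E_*\le4C_0E(0)$ improves to $E_*\le(3C_0+\frac14)E(0)$. By continuity and \eqref{uH2}, the solution exists on $[0,t_*]$, with
\[
\sup_{[0,t_*]}E\le4C_0E(0),\qquad E(t_*)\le\tfrac12E(0).
\]
The system is autonomous, so we may repeat the argument on each interval $[jt_*,(j+1)t_*]$. The solution is thus global, and $E(t)\le8C_0\,2^{-t/t_*}E(0)$.

Finally, the Leray projection of the momentum equation at $t=0$ shows that $E(0)\lesssim\|(u_0,\tau_0)\|_{H^2}$ for small data. Together with \eqref{uH2}, this proves part (ii) after decreasing $\delta$. \hfill$\square$

\begin{thebibliography}{99}

\bibitem{CFLW} Z. Chen, M. Fei, L. Liu, J. Wu, Sharp decay characterization for the Oldroyd-B system with only velocity dissipation, arXiv:2610.16228.

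\bibitem{Gal} G. P. Galdi, \emph{An Introduction to the Mathematical Theory of the Navier--Stokes Equations. Steady-State Problems}, 2nd ed., Springer, 2011.

\bibitem{GL} V. A. Gorodtsov, A. I. Leonov, On a linear instability of a plane parallel Couette flow of viscoelastic fluid, J. Appl. Math. Mech. 31 (1967), 310--319.

\bibitem{GS1} C. Guillop\'e, J.-C. Saut, Existence results for the flow of viscoelastic fluids with a differential constitutive law, Nonlinear Anal. 15 (1990), 849--869.

\bibitem{GS2} C. Guillop\'e, J.-C. Saut, Global existence and one-dimensional nonlinear stability of shearing motions of viscoelastic fluids of Oldroyd type, RAIRO Mod\'el. Math. Anal. Num\'er. 24 (1990), 369--401.

\bibitem{Has} B. Haspot, Existence of global strong solutions in critical spaces for barotropic viscous fluids, Arch. Ration. Mech. Anal. 202 (2011), 427--460.

\bibitem{KSS} M. Khalid, V. Shankar, G. Subramanian, Continuous pathway between the elasto-inertial and elastic turbulent states in viscoelastic channel flow, Phys. Rev. Lett. 127 (2021), 134502.

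\bibitem{LSM} R. G. Larson, E. S. G. Shaqfeh, S. J. Muller, A purely elastic instability in Taylor--Couette flow, J. Fluid Mech. 218 (1990), 573--600.

\bibitem{MvS} A. N. Morozov, W. van Saarloos, Subcritical finite-amplitude solutions for plane Couette flow of viscoelastic fluids, Phys. Rev. Lett. 95 (2005), 024501.

\bibitem{Pr} J. Pr\"uss, On the spectrum of $C_0$-semigroups, Trans. Amer. Math. Soc. 284 (1984), 847--857.

\bibitem{R85} M. Renardy, Existence of slow steady flows of viscoelastic fluids with differential constitutive equations, Z. Angew. Math. Mech. 65 (1985), 449--451.

\bibitem{R92} M. Renardy, A rigorous stability proof for plane Couette flow of an upper convected Maxwell fluid at zero Reynolds number, Eur. J. Mech. B Fluids 11 (1992), 511--516.

\bibitem{R95} M. Renardy, Nonlinear stability of flows of Jeffreys fluids at low Weissenberg numbers, Arch. Ration. Mech. Anal. 132 (1995), 37--48.

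\bibitem{RT} M. Renardy, B. Thomases, A mathematician's perspective on the Oldroyd B model: progress and future challenges, J. Non-Newtonian Fluid Mech. 293 (2021), 104573.

\bibitem{Rom} V. A. Romanov, Stability of plane-parallel Couette flow, Funct. Anal. Appl. 7 (1973), 137--146.

\bibitem{WRR} H. J. Wilson, M. Renardy, Y. Renardy, Structure of the spectrum in zero Reynolds number shear flow of the UCM and Oldroyd-B liquids, J. Non-Newtonian Fluid Mech. 80 (1999), 251--268.

\bibitem{Zhai} X. Zhai, Global solutions to the $n$-dimensional incompressible Oldroyd-B model without damping mechanism, arXiv preprint, 2018.

\bibitem{Zhu} Y. Zhu, Global small solutions of 3D incompressible Oldroyd-B model without damping mechanism, J. Funct. Anal. 274 (2018), 2039--2060.

\end{thebibliography}

\end{document}
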